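\documentclass[a4paper,12pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem*{faketheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\title{Arithmetically-free group-gradings of Lie algebras:\\ a quasi-polynomial bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $L$ be a Lie algebra graded by an arbitrary group, with $n$ non-zero components. Suppose that each component acts nilpotently on $L$, with index at most $e$. We show that $L$ is nilpotent, and that the logarithm of its class is at most $(ne+2)^{O(\log n \log\log n)}$. In particular, for \emph{every} arithmetically-free support $X$, the derived length and the logarithm of the class are at most quasi-polynomial in $|X|$. The known general bound was given by a recursion of Ackermann type.
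\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about Lie algebras $L = \bigoplus_{g \in G} L_g$ that are graded by a group $G$, so that $[L_g,L_h] \subseteq L_{gh}$ for all $g,h \in G$, and whose support $X := \{ g \in G \mid L_g \neq 0 \}$ is finite. Such gradings arise from automorphisms and derivations, and they are the standard tool for bounding the class of a finite group with a fixed-point-free automorphism. The finite supports that force nilpotency were determined by Moens, \cite{MoensI,MoensII}. He calls a finite set $X$ \emph{arithmetically-free} if it contains no progression $x, gx, g^2x, \ldots$ with $g \in X$ commuting with $x$.

\begin{theorem}[Moens] There is a function $H$ such that every Lie algebra with arithmetically-free support $X$ is nilpotent of class at most $H(|X|)$. Every other finite set supports a non-nilpotent Lie algebra. \end{theorem}

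The case $X = \Z_p \setminus \{0\}$, with $p$ prime, is Higman's theorem, \cite{Higman}; the best bound in that case is denoted by $h(p)$. The function $H$ is defined by a nested double recursion, of the kind that defines the Ackermann function. Two questions suggest themselves.

\begin{question} \label{QuestionBound} How large can the class be, in terms of $|X|$? \end{question}

\begin{question} \label{QuestionJacobson} An arithmetically-free support makes each component $L_g$ act nilpotently on $L$. Does this property alone bound the class? \end{question}

Published progress on Question \ref{QuestionBound} goes back to Kreknin and Kostrikin, \cite{Kreknin,KrekninKostrikin}, who proved that $h(p) \leq (p-1)^{2^{p-1}}$. Their method requires a \emph{good-ordering} of the support in the sense of Shalev, \cite{Shalev}: a total order in which $x+y$ never lies strictly between $x$ and $y$. Extending a theorem of Khukhro, \cite{Khukhro}, Moens obtained the following result in \cite{MoensI}.

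\begin{theorem}[Moens] If the support $X$ is arithmetically-free and admits a good-ordering, then the class is at most $|X|^{2^{|X|}}$. \end{theorem}

This doubly-exponential bound is still the one used in recent applications to groups, \cite{BurdeMoens}. In order to extend it to all arithmetically-free sets, Moens asks in \cite{MoensI} whether they all admit a good-ordering. We shall obtain a much smaller bound without any ordering. Throughout, $\log$ has base $2$, and we put
$$ E(n) := 4 \ell \, (4 + \ln \ell), \quad \text{where } \ell := \lceil \log (4n) \rceil . $$
Thus $E(n) = O(\log n \log\log n)$.

\begin{faketheorem}[\ref{TheoremFree}] Let $L$ be a Lie algebra graded by an arbitrary group. If the support $X$ is arithmetically-free, then the class $c$ of $L$ satisfies $\log c \leq (|X|^2+2)^{E(|X|)}$. \end{faketheorem}

The derived length is at most $1 + \log c$, so it is at most quasi-polynomial in $|X|$. This theorem is a special case of a positive answer to Question \ref{QuestionJacobson}.

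\begin{faketheorem}[\ref{TheoremMain}] Let $L$ be a Lie algebra graded by an arbitrary group, with $n$ non-zero components. If $\operatorname{ad}(L_g)^e = 0$ for every $g$, then $L$ is nilpotent, and its class $c$ satisfies $\log c \leq (ne+2)^{E(n)}$. \end{faketheorem}

The hypothesis means that all products of $e$ operators from $\operatorname{ad}(L_g)$ vanish. Nothing is assumed about the field, the dimension or the number of generators, and both theorems hold for Lie rings.

Let us compare theorem \ref{TheoremMain} with earlier work. In finite dimension, nilpotency follows from Jacobson's theorem on weakly-closed sets, \cite{Jacobson}, but with a bound that depends on the dimension. For finite cyclic grading groups, Bergen and Grzeszczuk proved solvability when $L_0$ acts nilpotently, \cite{BergenGrzeszczuk}. We do not know of an earlier proof of the qualitative statement for arbitrary grading groups.

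Both theorems will be deduced from a result about a single character $\chi : G \to \R/\Z$. Informally, theorem \ref{TheoremKernel} says the following. Suppose that the non-zero values of $\chi$ on $X$ stay at distance at least $2^{-b}$ from $0$, and that the subalgebra $\bigoplus_{\chi(g) = 0} L_g$ always acts nilpotently with index at most $f$. Then $L$ acts nilpotently with index at most
$$ f^{(ne+2)^{4b}} . $$
The essential point is that this is \emph{polynomial} in $f$. We can therefore afford to repeat the step, and $O(\log n)$ random characters suffice.

The proof is self-contained, but several of its ideas have a history. Placing the weights on a circle is the idea behind the orderings of Kreknin and Shalev. Lemma \ref{LemmaShort} and the first half of lemma \ref{LemmaSplitting} are variants of the collection argument of Kreknin and Kostrikin. Lemma \ref{LemmaHeight} is the usual argument for lowest-weight modules. Lemma \ref{LemmaRecords} uses Higman's observation, developed in \cite{MoensII}, that some segments of an extremal word act as Lie elements. Our extremal principle, however, is not lexicographical: at each step we take the shortest available factor.

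\paragraph{Structure of the text.} Section \ref{SectionSubsets} recalls arithmetically-free sets and constructs the characters. Section \ref{SectionGradings} derives the two theorems above from theorem \ref{TheoremKernel}, and gives applications to derivations and to finite groups. Theorem \ref{TheoremKernel} itself is proved in section \ref{SectionKernel}. We end with a remark on what remains open.

\section{Arithmetically-free subsets and characters} \label{SectionSubsets}

We use the definition in the following equivalent form, \cite{MoensI}.

\begin{definition}[Arithmetically-free subsets] A finite subset $X$ of a group is \emph{arithmetically-free} if, for all commuting $x,g \in X$, at least one of $x, gx, \ldots, g^{|X|}x$ lies outside $X$. \end{definition}

The equivalence is immediate: if these $|X|+1$ elements all lie in $X$, then two of them coincide, and the whole progression lies in $X$. Examples are $\Z_p \setminus \{0\}$, the finite subsets of $\Z^m \setminus \{0\}$, and the finite sum-free sets.

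A \emph{character} of an abelian group $(G,+)$ is a homomorphism $\chi : G \to \R/\Z$. We write $\| \theta \|$ for the distance from $\theta \in \R/\Z$ to $0$.

\begin{definition}[Separation] Let $b \geq 2$ be an integer. A character $\chi$ is \emph{$b$-separated} on a subset $Y$ of $G$ if every $g \in Y$ satisfies $\chi(g) = 0$ or $\| \chi(g) \| \geq 2^{-b}$. \end{definition}

\begin{lemma} \label{LemmaCharacters} Let $X$ be a subset of size $n \geq 1$ of an abelian group $G$. Put $\ell := \lceil \log(4n) \rceil$ and $b_t := 1 + \lceil \ell/t \rceil$. There are characters $\chi_1,\ldots,\chi_\ell$ such that the subgroups $K_0 := G$ and $K_t := K_{t-1} \cap \ker \chi_t$ have the following properties:
\begin{enumerate}
\item $\chi_t$ is $b_t$-separated on $X \cap K_{t-1}$, for $1 \leq t \leq \ell$;
\item $X \cap K_\ell \subseteq \{ 0 \}$.
\end{enumerate}
\end{lemma}

\begin{proof} Choose the $\chi_t$ independently, according to the Haar measure of the compact dual group of $G$. Let $g \in X \setminus \{0\}$ have order $q \in \{2,3,\ldots,\infty\}$. Then $\chi_t(g)$ is uniformly distributed in $\frac1q \Z/\Z$, or in $\R/\Z$ if $q = \infty$. It is zero with probability $1/q \leq 1/2$. So $g \in K_\ell$ with probability at most $2^{-\ell}$.

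Fix $t$, and put $\delta := 2^{-b_t}$. The event $0 < \| \chi_t(g) \| < \delta$ has probability at most $2\delta$, and it is impossible unless $1/q < \delta$. The probability that it occurs together with $g \in K_{t-1}$ is therefore at most $2 \delta^t \leq 2^{1-t-\ell}$. Summing over $t$ and $g$, we see that one of the two properties fails with probability at most $3 n 2^{-\ell} < 1$. \end{proof}

\section{Group-gradings of Lie algebras} \label{SectionGradings}

In this section we prove the results of the introduction, assuming theorem \ref{TheoremKernel}. The class of a Lie algebra is that of its underlying Lie ring, so we work with Lie rings from now on. Elements of $L_g$ are called homogeneous of \emph{weight} $g$. If $A$ is an additive subgroup of $L$ and $S$ is a subset of an $L$-module, then $A^k S$ denotes the additive span of all $a_1 \cdots a_k s$ with $a_i \in A$ and $s \in S$. The lower central series is $\gamma_k(L) := L^{k-1}L$. For a subgroup $K$ of $G$ we put $L_K := \bigoplus_{g \in K} L_g$.

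\subsection{Reduction to abelian grading groups}

The following lemma is taken from \cite{MoensI}. We include a proof, to show that no field is needed. Long brackets are left-associative.

\begin{lemma} \label{LemmaAbelian} If $x_i \in L_{g_i}$ and $[x_1,\ldots,x_k] \neq 0$, then $g_1,\ldots,g_k$ commute pairwise. \end{lemma}

\begin{proof} For $k = 2$ we have $[x_1,x_2] \in L_{g_1g_2} \cap L_{g_2g_1}$. Let $k \geq 3$. By induction, $g_1,\ldots,g_{k-1}$ commute pairwise, and so do $g_1g_2,g_3,\ldots,g_k$. The Leibniz rule writes our bracket as a sum of terms $[[x_1,\ldots],[x_2,\ldots]]$, in which $x_3,\ldots,x_k$ are distributed over the two factors. One such term is non-zero. Induction, applied to its factor containing $x_k$, shows that $g_k$ commutes with $g_1$ or with $g_2$. It therefore commutes with both. \end{proof}

So if $L_K$ has class at most $c$ for every abelian subgroup $K$, then $L$ has class at most $c$.

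\subsection{Admissible pairs}

Fix an abelian group $(G,+)$, a subset $X$ of size $n \geq 1$, and an integer $e \geq 1$. We put
$$ d := ne . $$

\begin{definition}[Admissible pair] A pair $(L,V)$ is \emph{admissible} if $L$ is a $G$-graded Lie ring with support contained in $X$, $V$ is an $L$-module, and
$$ L_g^e L = 0 \quad \text{and} \quad L_g^e V = 0 \quad \text{for all } g \in G. $$
For a subgroup $K$ of $G$, let $F(K)$ be the least $k \geq 1$ such that $L^k V = 0$ for all admissible pairs with $L = L_K$. If there is no such $k$, put $F(K) := \infty$. \end{definition}

The module $V$ is not assumed to be graded. Admissibility is preserved when we pass to a homogeneous subring of $L$, to a subquotient of $V$, or to the dual module
$$ V^\ast := \operatorname{Hom}(V,\Q/\Z), \qquad (x\lambda)(v) := -\lambda(xv). $$
We call the elements of $V^\ast$ \emph{functionals}. If $J$ is an additive subgroup of $V$ and $v \notin J$, then some functional vanishes on $J$ but not on $v$.

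\begin{lemma}[Short products] \label{LemmaShort} Let $(L,V)$ be admissible, and let $x_1,\ldots,x_k \in L$ be homogeneous. As an operator on $V$, the product $x_1 \cdots x_k$ is an integral combination of products $y_1 \cdots y_j$ with $j < d$. Here the $y$'s are iterated brackets of one or more $x$'s, and together they involve each $x_i$ exactly once. \end{lemma}

\begin{proof} We use induction on $k$, and may assume that $k \geq ne$ and that all $x_i$ are non-zero. Exchanging two adjacent factors changes the product by a product of $k-1$ factors, one of which is their bracket. So we may reorder the factors freely. Some $e$ of them have the same weight, and the product vanishes once these are adjacent. \end{proof}

\subsection{Lie algebras with nilpotent components}

\begin{theorem} \label{TheoremMain} Let $L$ be a Lie ring graded by an arbitrary group, with $n \geq 1$ non-zero components. If $L_g^e L = 0$ for every $g$, then $L$ is nilpotent, and its class $c$ satisfies
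$$ \log c \leq (ne+2)^{E(n)} . $$
\end{theorem}

\begin{proof} The bound is increasing in $n$. By lemma \ref{LemmaAbelian}, we may therefore assume that the grading group $G$ is abelian. Let $X$ be the support. The pair $(L,L)$ is admissible, so it suffices to bound $F(G)$.

Take $\chi_t$, $K_t$ and $b_t$ as in lemma \ref{LemmaCharacters}. Since $X \cap K_\ell \subseteq \{0\}$, we have $F(K_\ell) \leq e \leq 2^{d+2}$. We apply theorem \ref{TheoremKernel} to $K_{t-1}$ and $\chi_t$, for $t = \ell,\ldots,1$ in turn. This gives
$$ \log F(G) \leq (d+2)^{1 + 4(b_1 + \cdots + b_\ell)} . $$
Finally, $b_1 + \cdots + b_\ell \leq \sum_{t=1}^{\ell} (2 + \ell/t) \leq \ell(3 + \ln \ell)$, so the exponent is at most $E(n)$. \end{proof}

\begin{theorem} \label{TheoremFree} Let $L \neq 0$ be a Lie ring graded by an arbitrary group. If the support $X$ is arithmetically-free, then $L$ is nilpotent, and its class $c$ satisfies
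$$ \log c \leq (|X|^2+2)^{E(|X|)} . $$
\end{theorem}

\begin{proof} Let $g,x \in X$. If they do not commute, then $[L_g,L_x] = 0$. If they do, then $g^j x \notin X$ for some $j \leq |X|$, so that $L_g^{|X|} L_x = 0$. Theorem \ref{TheoremMain} therefore applies with $n = e = |X|$. \end{proof}

\subsection{Derivations and automorphisms}

In positive characteristic, the eigenvalues of a derivation generate an elementary abelian group. A non-cyclic group of this kind has no good-ordering, \cite{MoensI}. Our bound does not require one.

\begin{corollary} Let $L \neq 0$ be a Lie algebra over a field $\F$. Suppose that a derivation (respectively, an automorphism) of $L$ is annihilated by a non-zero polynomial with $n$ distinct roots. If these roots form an arithmetically-free subset of $(\overline{\F},+)$ (respectively, of $\overline{\F}^\times$), then the class $c$ of $L$ satisfies $\log c \leq (n^2+2)^{E(n)}$. \end{corollary}

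\begin{proof} The generalised eigenspaces form a grading of $L \otimes_{\F} \overline{\F}$, and subsets of arithmetically-free sets are arithmetically-free. \end{proof}

\begin{remark} For $X = \Z_p \setminus \{0\}$ with $p \geq 3$, a single character suffices. We take $n = e = p-1$, $f = 2$ and $b = \lceil \log p \rceil$ in theorem \ref{TheoremKernel}, and obtain $\log h(p) \leq p^{8 \lceil \log p \rceil}$. \end{remark}

The next application needs the full generality of theorem \ref{TheoremMain}. Let $q$ be a prime, and let $A \cong \Z_q^3$ act on a finite group $\Gamma \neq 1$ of order prime to $q$. Ward proved that $\Gamma$ is nilpotent if $C_\Gamma(a)$ is nilpotent for all non-trivial $a \in A$, \cite{Ward}. Shumyatsky proved that the class of $\Gamma$ is then bounded in terms of $q$ and the classes of these centralisers, \cite{Shumyatsky}.

\begin{corollary} In this situation, suppose that $C_\Gamma(a)$ has class at most $e$ for all non-trivial $a \in A$. Then the class $c$ of $\Gamma$ satisfies $\log c \leq (q^3e+2)^{E(q^3)}$. In particular, for fixed $q$, the derived length of $\Gamma$ is bounded by a polynomial in $e$. \end{corollary}

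\begin{proof} By Ward's theorem, $\Gamma$ is nilpotent. Let $L$ be its associated Lie ring, tensored with $\Z[\omega]$ for a primitive $q$-th root of unity $\omega$. Then $L$ has class $c$. Since $q$ is invertible on $L$, the common eigenspaces of $A$ grade $L$ by the dual group of $A$. The action is coprime, so the fixed points of $a$ in $\gamma_i(\Gamma)/\gamma_{i+1}(\Gamma)$ are images of elements of $C_\Gamma(a)$. Hence $C_L(a)$ has class at most $e$ for $a \neq 1$. Any two characters $g,h$ of $A$ are trivial on a common element $a \neq 1$. Then $L_g, L_h \subseteq C_L(a)$, so that $L_g^e L_h = 0$. Now apply theorem \ref{TheoremMain}. \end{proof}

\section{Passing to the kernel of a character} \label{SectionKernel}

We keep $G$, $X$, $n$, $e$ and $d = ne$ as in the definition of admissible pairs. The aim of this section is the following theorem.

\begin{theorem} \label{TheoremKernel} Let $K$ be a subgroup of $G$, and let $\chi$ be a character that is $b$-separated on $X \cap K$. If $F(K \cap \ker \chi) \leq f$ for an integer $f \geq 2$, then
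$$ \log F(K) \leq (d+2)^{4b} \log f . $$
\end{theorem}

We fix $K$, $\chi$, $b$ and $f$, and we put
$$ K' := K \cap \ker \chi, \qquad \delta := 2^{-b}, \qquad \nu := (f+1)^{d/\delta} . $$

\begin{definition}[Window] For real numbers $\alpha,\beta \geq 0$, the \emph{window} $L[\alpha,\beta]$ is the sum of those $L_g$ for which $\chi(g)$ has a representative in $[-\alpha,\beta]$. Let $N(\alpha,\beta)$ be the least $k \geq 1$, or $\infty$, such that
$$ L[\alpha,\beta] \, v = 0 \quad \Longrightarrow \quad L^k v = 0 $$
holds for all admissible pairs $(L,V)$ with $L = L_K$ and all $v \in V$. \end{definition}

\paragraph{Strategy of the proof.} If $\alpha + \beta \geq 1$, then the window is all of $L$, and $N(\alpha,\beta) = 1$. At the other extreme we have $L[\delta/2,\delta/2] = L_{K'}$, and a bound for $N(\delta/2,\delta/2)$ easily bounds $F(K)$. We connect the two extremes by bounding $N(\alpha,\beta)$ in terms of $N(\alpha,\alpha+\beta)$. This takes three ingredients.
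\begin{enumerate}
\item From a vector killed by $L[\alpha,\beta]$ we build an $\R$-graded module $M$ of bounded height. On $M$, all products of $\nu$ factors vanish.
\item We apply $N(\alpha,\alpha+\beta)$ to a coadjoint module. It shows that from every long element of $M$ one can split off a factor, and retain a definite fraction of the length.
\item Using this $\nu$ times would give a bound exponential in $\nu$. But if we always split off a shortest factor, then the loss of length is controlled by at most $d$ of the steps.
\end{enumerate}
The windows grow like the Fibonacci numbers, so $2b$ rounds suffice.

\subsection{Modules of bounded height}

\begin{lemma} \label{LemmaHeight} Let $P$ be a Lie ring and $M$ a $P$-module, both graded by $\R$; call the degree \emph{height}. Let $P_\circ$ be the component of height $0$. Suppose that all other heights of $P$ have absolute value at least $\delta$, that $P_\circ^f M = 0$, and that the heights of $M$ lie in an interval $[a, a + j\delta)$, with $j \geq 0$ an integer. Then $P^{\nu_j} M = 0$, where $\nu_j := (f+1)^j - 1$. \end{lemma}

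\begin{proof} We use induction on $j$. For $j = 0$ we have $M = 0$. Let $j \geq 1$, and let $B$ be the sum of the components of $M$ with height in $[a,a+\delta)$. Put $B_i := P_\circ^i B$, so that $B_{i+1} \subseteq B_i$, and let $M_i$ be the submodule generated by $B_i$. We obtain a chain of graded submodules
$$ M \supseteq M_0 \supseteq P M_0 \supseteq M_1 \supseteq P M_1 \supseteq \cdots \supseteq PM_{f-1} \supseteq M_f = 0 . $$
The submodule $PM_i$ is spanned by elements $p_1 \cdots p_k w$ with $k \geq 1$, $w \in B_i$ and homogeneous $p_1,\ldots,p_k$. By the usual collection process, we may assume that the factors of positive height stand on the left, and those of negative height on the right. If there is a negative factor, then the element is zero. If there is none, but there is a positive factor, then all its components have height at least $a + \delta$. Otherwise it lies in $B_{i+1}$.

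So the $f+1$ quotients $M/M_0$ and $PM_i/M_{i+1}$ have their heights in $[a+\delta,a+j\delta)$, and they are killed by $P^{\nu_{j-1}}$. The other $f$ quotients are killed by $P$. It remains to note that $(f+1)\nu_{j-1} + f = \nu_j$. \end{proof}

\subsection{Shortest factors and records}

\begin{lemma} \label{LemmaRecords} Let $P$ be a Lie ring graded by weights in $X$ and, simultaneously, by \emph{lengths} $1,2,\ldots$. Let $P_0$ be its component of weight $0$. Let $M = \bigoplus_{k \geq 1} M_k$ be a $P$-module graded by length, and let $W \geq 2$. Suppose that
\begin{enumerate}[(a)]
\item $P_0^e M = 0$ and $P^\nu M = 0$;
\item $M_k \subseteq \sum_{k/W \leq j < k} P M_j$ for all $k \geq W$.
\end{enumerate}
Then $M_k = 0$ for all $k \geq (\nu W)^{d+1}$. \end{lemma}

\begin{proof} In this proof, homogeneous means homogeneous for both weight and length. We say that a non-zero functional has length $k$ if it vanishes on all $M_j$ with $j \neq k$. Suppose that $M_{k_0} \neq 0$, and choose a functional $\lambda_0$ of length $k_0$.

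Given $\lambda_{i-1}$ of length $k_{i-1} \geq W$, choose a homogeneous $p_i \in P$ with $p_i \lambda_{i-1} \neq 0$, whose length $s_i$ is \emph{as small as possible}. Put $\lambda_i := p_i \lambda_{i-1}$. By (b), such an element exists, and the length $k_i = k_{i-1} - s_i$ of $\lambda_i$ satisfies
\begin{equation} \label{EquationLoss} k_i \geq k_{i-1}/W . \end{equation}
The process stops at some $\lambda_r$ with $k_r < W$, and (a) gives $r < \nu$. We shall show that $k_0 < (\nu W)^{d+1}$, and may assume that $r \geq 1$.

Call an index $i$ a \emph{record} if $s_i > s_j$ for all $i < j \leq r$. Let $i_1 < \cdots < i_m = r$ be the records. Let $\sigma_j \in G$ be the sum of the weights of $p_1,\ldots,p_j$.

\emph{There are at most $d$ records.} Let $i$ be a record. For $j > i$, the element $p_j$ is shorter than $p_i$, so $p_j \lambda_{i-1} = 0$ by the choice of $p_i$. Induction on $j$ therefore gives
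\begin{equation} \label{EquationLink} \lambda_j = [p_j,[p_{j-1},\ldots,[p_{i+1},p_i]\ldots]] \, \lambda_{i-1} \qquad (i \leq j \leq r). \end{equation}
So $\lambda_j$ is obtained from $\lambda_{i-1}$ by a \emph{single} element of $P$, of weight $\sigma_j - \sigma_{i-1}$. In particular, this weight lies in $X$.

Consider the $m$ indices $i_2 - 1 < \cdots < i_m - 1 < r$. By \eqref{EquationLink} with $i = i_1$, the corresponding $\sigma_j$ all lie in $\sigma_{i_1-1} + X$. If $m > ne$, then $e+1$ of these indices have the same $\sigma_j$. By \eqref{EquationLink}, each of the corresponding functionals is obtained from the preceding one by an element of $P_0$. This contradicts $P_0^e M = 0$. Hence $m \leq d$.

\emph{The records control the length.} Put $i_0 := 0$, and let $1 \leq a \leq m$. The index $i_a$ is the last one at which $\max \{ s_j \mid j > i_{a-1} \}$ is attained. So $s_j \leq s_{i_a} < k_{i_a - 1}$ for all $j > i_{a-1}$. Together with \eqref{EquationLoss}, this yields
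$$ k_{i_{a-1}} \; = \; k_{i_a - 1} + \sum_{i_{a-1} < j < i_a} s_j \; \leq \; \nu \, k_{i_a - 1} \; \leq \; \nu W k_{i_a} . $$
We conclude that $k_0 \leq (\nu W)^m k_r < (\nu W)^{d+1}$. \end{proof}

\subsection{Splitting long elements}

\begin{lemma} \label{LemmaSplitting} Let $(L,L)$ be admissible, with $L = L_K$. Suppose that $L$ is graded by weight and length simultaneously, and that it is generated by its elements of length $1$. Suppose that $N := N(\alpha,\beta)$ is finite, and put $W := 4dN$. Then every homogeneous element of length $k \geq W$ is a sum of brackets $[y,u]$ of the same weight and length, where $y \in L[\alpha,\beta]$ and $u \in L$ are homogeneous and both have length at least $k/W$. \end{lemma}

\begin{proof} Put $s := \lceil k/W \rceil$. Then $s \leq 2k/W$, so that $s + dsN \leq k$. Let $I$ be the ideal spanned by the elements of length at least $s$. The terms $\gamma_j(I)$ are ideals of $L$.

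Apply lemma \ref{LemmaShort} to a product of $ds$ homogeneous elements acting on $L$. Each resulting product has fewer than $d$ factors and total length at least $ds$. So one of its factors lies in $I$. It follows that $L^{ds} \gamma_j(I) \subseteq \gamma_{j+1}(I)$ for all $j$. Since $L$ is generated in length $1$, the elements of length $k$ lie in
$$ L^{k-s} I \subseteq L^{dsN} I \subseteq \gamma_{N+1}(I) . $$

Now let $J := [I[\alpha,\beta], I]$, and let $\lambda \in I^\ast$ vanish on $J$. This says that $I[\alpha,\beta] \lambda = 0$. The pair $(I,I^\ast)$ is admissible, so $I^N \lambda = 0$ by the definition of $N$. In other words, $\lambda$ vanishes on $\gamma_{N+1}(I)$. As $\lambda$ was arbitrary, we obtain $\gamma_{N+1}(I) \subseteq J$. The lemma follows by taking homogeneous components. \end{proof}

\subsection{Widening the window}

\begin{proposition} \label{PropositionWiden} Let $\alpha, \beta \geq 0$, and let $N'$ be either $N(\alpha,\alpha+\beta)$ or $N(\alpha+\beta,\beta)$. Then
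$$ N(\alpha,\beta) \leq (4 d \nu N')^{d+1} . $$
\end{proposition}

\begin{proof} Replacing $\chi$ by $-\chi$ exchanges the two arguments of $N$. So we may assume that $N' = N(\alpha,\alpha+\beta) < \infty$. Put $W := 4dN'$. Let $(L,V)$ be admissible with $L = L_K$, and let $v \in V$ satisfy $L[\alpha,\beta] v = 0$.

Let $R$ be the commutative ring with $\Z$-basis $t^k z^h$, where $k \geq 0$ is an integer and $h$ is real. Then $L \otimes R$ acts on $V \otimes R$. A \emph{letter} of weight $g$, length $k \geq 1$ and height $h$ is an element
$$ x \, t^k z^h, \quad \text{where } x \in L_g \cap \gamma_k(L), \quad h \equiv \chi(g) \bmod \Z, \quad h \geq -\alpha . $$
We call it \emph{positive} if $h > 0$. The following facts are immediate.
\begin{enumerate}[(i)]
\item Letters of height at most $\beta$ kill $v$.
\item The bracket of a letter and a positive letter is a letter.
\item If $p$ is a letter, then so is $zp$. If $p$ has height at least $1$, then so is $z^{-1}p$.
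\end{enumerate}
Let $P$ be the Lie subring generated by the letters. It is graded by weight, length and height. A \emph{word} is an element $p_1 \cdots p_j v$, where $j \geq 1$ and the $p_i$ are letters. It is positive if all its letters are. Let $U$ be the span of the words. It is a $P$-module, graded by length and height, and $zU \subseteq U$ by (iii). We put
$$ M := U / zU, $$
and we write $U_k$ and $M_k$ for the components of length $k$. We shall apply lemma \ref{LemmaRecords} to $M$.

\emph{Step 1: $U$ is spanned by positive words.} Take a word that is not positive, and move its rightmost non-positive letter to the right. It kills $v$, by (i). By (ii), the correction terms are words with fewer letters. The claim follows by induction on the number of letters.

\emph{Step 2: hypothesis (a).} By step 1 and lemma \ref{LemmaShort}, $U$ is spanned by positive words with fewer than $d$ letters. If one of the letters has height at least $1$, then the word lies in $zU$, by (iii). So the heights of $M$ lie in $[0,d)$.

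A non-zero element of $P$ of weight $g$ and height $h$ has $g \in X \cap K$ and $h \equiv \chi(g) \bmod \Z$. Since $\chi$ is $b$-separated, we have $h = 0$ or $|h| \geq \delta$. If $h = 0$, then $g \in K'$. We know that $L_{K'}^f V = 0$, so lemma \ref{LemmaHeight} applies with $j = d/\delta$. It gives $P^\nu M = 0$. Also, $P_0^e M = 0$ because $L_0^e V = 0$.

\emph{Step 3: hypothesis (b).} Let $k \geq W$. We show that every positive word $p_1 \cdots p_j v$ of length $k$ lies in $\sum_{k/W \leq i < k} P U_i$, by induction on $j$.

Suppose first that $j = 1$, and let $p_1 = x t^k z^h$. By (i), we may assume that $h > \beta$. The Lie ring $\widetilde{L} := \bigoplus_{i \geq 1} \gamma_i(L) t^i$ satisfies the hypotheses of lemma \ref{LemmaSplitting}. So $xt^k$ is a sum of brackets $[y,u]$, where $y \in \widetilde{L}[\alpha,\alpha+\beta]$ and $u \in \widetilde{L}$ are homogeneous of length at least $k/W$. For each bracket, let $h' \in [-\alpha,\alpha+\beta]$ represent the value of $\chi$ on the weight of $y$. Then
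$$ h - h' > \beta - (\alpha + \beta) = -\alpha . $$
So \emph{both} $p := y z^{h'}$ and $q := u z^{h-h'}$ are letters. Our word is the sum of the elements $p(qv) - q(pv)$, and these have the required form.

Now let $j \geq 2$. Reordering the letters changes the word by positive words with fewer letters. So we may assume that $p_1$ is a shortest letter. Then $p_2 \cdots p_j v$ has length at least $k/2 \geq k/W$, as required.

\emph{Step 4: conclusion.} Let $k := (\nu W)^{d+1}$. Lemma \ref{LemmaRecords} gives $M_k = 0$. So $U_k = z^i U_k$ for all $i \geq 1$. By step 1, all heights in $z^i U_k$ exceed $i$. Hence $U_k = 0$. Every homogeneous $x \in L$ gives rise to a letter $x t z^h$ of length $1$, so that $L^k v = 0$. \end{proof}

\subsection{A recursive upper bound}

\begin{lemma} \label{LemmaStart} We have $F(K) \leq f \cdot N(\delta/2,\delta/2)$. \end{lemma}

\begin{proof} We may assume that $N := N(\delta/2,\delta/2)$ is finite. Let $(L,V)$ be admissible with $L = L_K$. Then $L[\delta/2,\delta/2] = L_{K'}$. Consider the submodules $S_i := \{ v \in V \mid L^{iN} v = 0 \}$.

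We claim that $L_{K'}^i v = 0$ implies $v \in S_i$. This is clear for $i = 0$. For $i \geq 1$, induction gives $L_{K'} v \subseteq S_{i-1}$. The definition of $N$, applied to $V/S_{i-1}$, then gives $L^N v \subseteq S_{i-1}$, as claimed. Since $L_{K'}^f V = 0$, we obtain $V = S_f$. \end{proof}

\begin{proof}[Proof of theorem \ref{TheoremKernel}] Put $(\alpha_0,\beta_0) := (\delta/2,\delta/2)$. Obtain $(\alpha_{i+1},\beta_{i+1})$ from $(\alpha_i,\beta_i)$ by replacing a smallest entry with $\alpha_i + \beta_i$. Each step multiplies the sum of the entries by at least $3/2$. So $\alpha_{2b} + \beta_{2b} \geq (9/4)^b \delta \geq 1$. Writing $N_i := N(\alpha_i,\beta_i)$, we thus have $N_{2b} = 1$.

Put $A := 4d \, 2^b \log f$. Since $f + 1 \leq f^2$, we have
$$ \log (4d\nu) = 2 + \log d + d \, 2^b \log(f+1) \leq A . $$
Proposition \ref{PropositionWiden} gives $\log N_i \leq (d+1)(A + \log N_{i+1})$, and therefore
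$$ A + \log N_i \leq (d+2)(A + \log N_{i+1}) . $$
By lemma \ref{LemmaStart},
$$ \log F(K) \leq \log f + \log N_0 \leq A + \log N_0 \leq (d+2)^{2b} A . $$
Finally, $4d \, 2^b \leq (d+2)^{2+b} \leq (d+2)^{2b}$, because $b \geq 2$. \end{proof}

\begin{remark} Each widening of the window multiplies the logarithm of the bound by about $d$, the number of records allowed in lemma \ref{LemmaRecords}. This is why our exponents grow with $n$. We have not been able to remove this loss, and we do not know whether the derived length of a Lie algebra with arithmetically-free support $X$ is bounded by a polynomial in $|X|$. \end{remark}

\end{document}
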